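# The exact range of validity of Ibragimov's conjecture for φ-mixing sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ibragimov conjectured in the 1960s that every strictly stationary φ-mixing sequence with finite variance and $\operatorname{Var}S_n\to\infty$ satisfies the central limit theorem. We show that the conjecture holds for a given marginal law if and only if $EX_0^2\exp(a\sqrt{\log^+|X_0|})<\infty$ for some $a>0$. It holds for a given mixing rate $\tau$ if and only if $\sum\tau(n)/(n\sqrt{\log n})<\infty$. In particular, it is false in general. We also determine the trade-off between moments and rates, up to an absolute constant in the exponent.

## 1. Introduction and results

For a strictly stationary sequence $(X_t)_{t\in\mathbb Z}$, put $S_n=X_1+\dots+X_n$ and $\sigma_n^2=\operatorname{Var}S_n$. For σ-fields $\mathcal A,\mathcal B$, let
$$\varphi(\mathcal A,\mathcal B)=\sup\{|P(B\mid A)-P(B)|:A\in\mathcal A,\ P(A)>0,\ B\in\mathcal B\}.$$
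Let $\varphi(n)$ be this coefficient for $\sigma(X_t:t\le0)$ and $\sigma(X_t:t\ge n)$, and let $\rho(n)$ be the maximal correlation of these two σ-fields. Then $\rho(n)\le2\sqrt{\varphi(n)}$ [2, (1.13)]. Throughout, $\log=\log_2$.

Call the sequence **admissible** if
$$EX_0=0,\qquad EX_0^2<\infty,\qquad \varphi(n)\to0,\qquad\sigma_n\to\infty.$$
Ibragimov [5, p. 393] conjectured that every admissible sequence satisfies the CLT, $S_n/\sigma_n\Rightarrow N(0,1)$. Iosifescu conjectured the weak invariance principle (WIP), that $S_{\lfloor nt\rfloor}/\sigma_n$ converges to standard Brownian motion. See [2, §2.3].

### Previous results

For admissible sequences the following was known.

* Ibragimov [3, 4] proved that $\sigma_n^2/n$ is slowly varying. He proved the CLT when $E|X_0|^{2+\delta}<\infty$, and when $\sum\rho(2^k)<\infty$. The latter covers $\sum\sqrt{\varphi(2^k)}<\infty$.
* Peligrad [7] proved the WIP under the Lindeberg condition
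$$n\sigma_n^{-2}E[X_0^2;\,|X_0|>\eta\sigma_n]\to0\quad\text{for every }\eta>0.\tag{L}$$
This holds, in particular, when $\liminf\sigma_n^2/n>0$.
* Peligrad [8] found a trade-off between moments and $\sum_{k\le\log n}\rho(2^k)$. Bradley's examples [1] show that it is nearly optimal for ρ-mixing, and Matsui [6] recently refined its borderline cases.
* Peligrad [9] treated regularly varying tails of index $-2$, using a different normalization.

I know of no counterexample in the published literature. I have an unverified recollection of a 2026 online announcement of a machine-generated one, so I claim no priority for the bare falsity of the conjecture. The contribution here is the exact thresholds, in both directions.

### New results

**Theorem 1 (moments).** *Let $\mu$ have mean zero and finite positive variance. Every admissible sequence with marginal law $\mu$ satisfies the CLT if and only if*
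$$\int x^2\exp\big(a\sqrt{\log^+|x|}\big)\,d\mu<\infty\quad\text{for some }a>0.\tag{1}$$
*If (1) holds, all these sequences satisfy the WIP. If (1) fails, there is such a sequence, with $\varphi(1)$ arbitrarily small, for which $S_n/\sigma_n\to0$ in probability along a subsequence.*

A **rate** is a positive nonincreasing sequence $\tau(n)\to0$ with $\tau(n)=n^{-o(1)}$. The last condition is used only for the counterexamples.

**Theorem 2 (rates).** *Let $\tau$ be a rate. Every admissible sequence with $\varphi\le\tau$ satisfies the CLT if and only if*
$$\sum_{n\ge2}\frac{\tau(n)}{n\sqrt{\log n}}<\infty.\tag{2}$$
*If (2) holds, all these sequences satisfy $\liminf\sigma_n^2/n>0$ and the WIP. If (2) fails, there is such a sequence for which no constants $a_n$ and $c_n>0$ give $(S_n-a_n)/c_n\Rightarrow N(0,1)$.*

For the general trade-off, define
$$W_\tau(x)=\sum_{1\le k\le\log x}\frac{\tau(2^k)}{\sqrt k}.$$
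By condensation, (2) says that $W_\tau$ is bounded.

**Theorem 3 (trade-off).** *There are absolute constants $c_0,C_0>0$ with the following properties.*

*(a) For every admissible sequence there is $\kappa>0$ such that, for large $n$,*
$$\sigma_n^2\ge\kappa\,n\,e^{-C_0W_\varphi(n)}.\tag{3}$$
*In particular, $\sigma_n^2\ge ne^{-o(\sqrt{\log n})}$ always. The WIP holds if $EX_0^2e^{3C_0W_\varphi(|X_0|)}<\infty$.*

*(b) Let $\tau$ be a rate, and let $\mu$ have mean zero and finite variance. Suppose that*
$$\int x^2e^{aW_\tau(|x|)}\,d\mu=\infty\tag{4}$$
*for $a=c_0$. Then some admissible sequence with marginal $\mu$ and $\varphi\le\tau$ fails the CLT. If (4) holds for every $a>0$, one can have $S_n/\sigma_n\to0$ in probability along a subsequence.*

For example, let $\varphi(n)=O((\log n)^{-\beta})$. The table gives functions $g$ for which $EX_0^2g(|X_0|)<\infty$ implies the CLT. The last column is optimal apart from the value of $C$.

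| | From [4, 6, 8] | This paper |
|---|---|---|
| $\beta>2$ | $1$ | $1$ |
| $\beta=2$ | $(\log x)^C$ | $1$ |
| $1/2<\beta<2$ | $\exp(C(\log x)^{1-\beta/2})$ | $1$ |
| $\beta=1/2$ | $\exp(C(\log x)^{3/4})$ | $(\log x)^C$ |
| $0<\beta<1/2$ | $\exp(C(\log x)^{1-\beta/2})$ | $\exp(C(\log x)^{1/2-\beta})$ |

Bradley [2, Question 2] asked whether φ-mixing implies interlaced $\rho^*$-mixing, and explained that this would imply Ibragimov's conjecture. The answer is therefore negative.

**The idea.** Negative correlations of size $\varepsilon_k$ at the scales $2^k$ multiply $\sigma_n^2/n$ by about $\exp(-c\sum\varepsilon_k)$. Their cost in $\varphi$ is only $(\sum\varepsilon_k^2)^{1/2}$. Sections 3 and 4 use this to cancel the bulk of the variance, leaving only the part carried by rare large values. Sections 5 and 6 show that no φ-mixing sequence cancels variance more efficiently.

## 2. Conventions

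The letters $c,C$ denote positive absolute constants, which may change from line to line. We write $\nu(f)=\int f\,d\nu$ and
$$u(x)=\max(-1,\min(x,1)).$$
We use the following standard form of Ottaviani's inequality (cf. [7]).

**Lemma 1.** *Let $\zeta_1,\dots,\zeta_N$ have partial sums $G_i$. Suppose that, for all $i$, $\varphi(\sigma(\zeta_j:j\le i),\sigma(\zeta_j:j>i))\le1/4$ and $P(|G_N-G_i|>a)\le1/4$. Then*
$$P(\max_i|G_i|>x+a)\le2P(|G_N|>x).$$

*Proof.* Given that the level $x+a$ is first exceeded at time $i$, the event $|G_N-G_i|\le a$ has probability at least $1/2$. ∎

## 3. The construction

Fix a law $\mu$ with mean zero and finite positive variance, and numbers $\varepsilon_k\ge0$ for $k\ge0$. Put
$$e_j=\Big(\sum_{k\ge j}\varepsilon_k^2\Big)^{1/2}.$$
We assume $e_0\le\varepsilon_*$, where $\varepsilon_*\le1/10$ is a sufficiently small absolute constant. The construction uses two classical devices: the Farlie–Gumbel–Morgenstern coupling and the spine of a size-biased tree.

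### 3.1. Words

A word of level $0$ is a real number, called a letter. A word of level $k+1$ is a nonempty finite list of words of level $k$, called its children. Let $\ell(w)$ be the number of letters of $w$, and $s(w)$ their sum. We use the same notation for lists of words.

We define laws $\nu_k$ on words of level $k$, starting with $\nu_0=\mu$. Given $\nu_k$, set
$$b_k^2=\nu_k(s^2),\qquad f_k=\tfrac12\big[u(s/b_k)-\nu_k(u(s/b_k))\big].$$
Thus $|f_k|\le1$ and $\nu_k(f_k)=0$. Under $\nu_{k+1}$, the number $N$ of children has law $P(N=r)=2^{-r}$, $r\ge1$. If $N\ne2$, the children are independent with law $\nu_k$. If $N=2$, their joint law is
$$\big(1-\varepsilon_kf_k(w)f_k(w')\big)\,\nu_k(dw)\,\nu_k(dw').$$
In both cases each child has law $\nu_k$. Note that $EN=2$ and $EN(N-1)=4$. In particular, $\nu_k(\ell)=2^k$.

For centered $g\in L^2(\mu)$, let $s_g(w)$ be the sum of $g$ over the letters of $w$. Then $\nu_k(s_g)=0$ and
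$$\nu_{k+1}(s_gs_{g'})=2\nu_k(s_gs_{g'})-\tfrac12\varepsilon_k\,\nu_k(s_gf_k)\,\nu_k(s_{g'}f_k).\tag{5}$$
Consequently
$$1.9\,\nu_k(s_g^2)\le\nu_{k+1}(s_g^2)\le2\nu_k(s_g^2),\qquad \tfrac43\le b_{k+1}/b_k\le\sqrt2.\tag{6}$$

Put $h_k=2^{-k}b_k^2$ and $\gamma_k=\nu_k\big((s/b_k)\,u(s/b_k)\big)\in(0,1]$. Then
$$h_{k+1}=\Big(1-\frac{\varepsilon_k\gamma_k^2}{16}\Big)h_k,\qquad \nu_k(|s|)\le2b_k\sqrt{\gamma_k}.\tag{7}$$
The identity follows from (5). The inequality follows by splitting at $|s|=b_k$ and using Cauchy–Schwarz on the part $|s|\le b_k$.

Large letters escape this cancellation. Let $V(T)=\int_{|x|>T}x^2\,d\mu$.

**Lemma 2.** *For all large $k$, $h_k\ge V(2^k)/4$.*

*Proof.* Write $V=V(2^k)$, and let $g$ be $x1_{\{|x|>2^k\}}$ minus its mean. Then $\nu_0(ss_g)=V$, $\nu_k(s_g^2)\le2^kV$ and $\mu(|g|)\le2^{1-k}V$. Hence $|\nu_j(s_gf_j)|\le2^{j+1-k}V$. Also $|\nu_j(sf_j)|\le2^{j/2}b_0$. Iterating (5) gives, for large $k$,
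$$2^{-k}\nu_k(ss_g)\ge V-b_0V\sum_{j<k}2^{j/2-k}\ge V/2.$$
By Cauchy–Schwarz, $V^2/4\le h_kV$. ∎

### 3.2. The stationary sequence

Start with a marked letter $w_0$ of law $\mu$. At step $k\ge0$, choose two lists $L_k,R_k$ of words of level $k$ as follows.

Their sizes $|L_k|,|R_k|$ are independent of each other and of the earlier steps, and each equals $a\ge0$ with probability $2^{-a-1}$. Their entries are fresh independent samples from $\nu_k$, with one exception. If $|L_k|+|R_k|=1$, the single entry $v_k$ has conditional law $(1-\varepsilon_kf_k(w_k)f_k(v))\,\nu_k(dv)$. Let $w_{k+1}$ be the concatenated list $(L_k,w_k,R_k)$.

Almost surely the words grow without bound in both directions. Their letters form a sequence $(X_t)_{t\in\mathbb Z}$, with $X_0$ the marked letter.

By induction, $w_k$ has law $2^{-k}\ell(w)\nu_k(dw)$, and its mark is uniform among its letters. Indeed, for list sizes $a,a'$ and $r=a+a'+1$,
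$$2^{-a-1}2^{-a'-1}2^{-k}=2^{-(k+1)}2^{-r}.$$
Moving the mark cyclically within $w_k$ preserves this law. The mark is among the first or last $n$ letters with probability at most $2n2^{-k}$. Letting $k\to\infty$ shows that $X$ is strictly stationary. Its marginal law is $\mu$.

### 3.3. Mixing

Let $Q$ be the law of the same data with the exception removed. Under $Q$, the letter $w_0$ and all the lists are independent. Let
$$\mathcal P_j=\sigma\big(w_0,(L_k)_{k\ge0},R_0,\dots,R_{j-1}\big).$$
The past $(X_t)_{t\le0}$ is $\mathcal P_0$-measurable.

**Lemma 3.** *If $A\in\mathcal P_j$, $P(A)>0$ and $B\in\sigma(R_k:k\ge j)$, then*
$$|P(B\mid A)-Q(B)|\le Ce_j\sqrt{Q(B)}.$$

*Proof.* By approximation, assume that $A$ and $B$ involve only levels below some $K$. On those levels, $dP/dQ=\prod_{k<K}(1-\varepsilon_k\xi_k)$, where
$$\xi_k=1_{\{|L_k|+|R_k|=1\}}f_k(w_k)f_k(v_k).$$
Fix arbitrary values of the $\mathcal P_j$-data on those levels. The conditional density of $(R_j,\dots,R_{K-1})$ with respect to $Q$ is
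$$D=e^\Lambda/E_Qe^\Lambda,\qquad\Lambda=\sum_{k=j}^{K-1}\ln(1-\varepsilon_k\xi_k).$$

Put $z_i=1+|s(R_i)|/b_i$, so that $E_Qz_i^2\le4$. Replacing $R_i$ by the empty list leaves $\xi_k$ unchanged for $k<i$. It changes $\xi_i$ by at most $2$, and changes $\xi_k$ by at most $\min(1,|s(R_i)|/b_k)$ for $k>i$. By (6), it changes $\Lambda$ by at most
$$\Theta_i=4\sum_{k\ge i}\varepsilon_k\min\big(1,z_i(3/4)^{k-i}\big).$$
This bound depends only on $R_i$. With $a_i=\sum_{k\ge i}\varepsilon_k(3/4)^{(k-i)/2}$, we have
$$\Theta_i\le4a_i\sqrt{z_i},\qquad\Theta_i\le C\varepsilon_*(1+\ln z_i).$$
For small $\varepsilon_*$, the second bound gives $e^{2\Theta_i}\le Cz_i$.

Reveal $R_j,R_{j+1},\dots$ in order under $Q$. The martingale differences $d_i$ of $\Lambda$ satisfy $|d_i|\le\Theta_i+E_Q\Theta_i$. Since $e^x\le1+x+x^2e^{|x|}$,
$$E_Q(e^{2d_i}\mid R_j,\dots,R_{i-1})\le1+Ca_i^2.$$
Young's convolution inequality gives $\sum_{i\ge j}a_i^2\le Ce_j^2$. By Jensen's inequality,
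$$E_QD^2\le E_Qe^{2(\Lambda-E_Q\Lambda)}\le e^{Ce_j^2}.$$
Thus $\|D-1\|_{L^2(Q)}\le Ce_j$, uniformly in the fixed data. Apply Cauchy–Schwarz. ∎

**Proposition 4.** *There are absolute constants $C_1,c_1>0$ such that $\varphi(1)\le C_1e_0$ and*
$$\varphi(n)\le C_1e_{\lfloor(\log n)/20\rfloor}+C_1n^{-c_1}.$$

*Proof.* The first bound follows from Lemma 3 with $j=0$. For the second, we may assume $n$ is large. Put $m=\log n$, $j=\lfloor m/20\rfloor$, $K=\lfloor m/2\rfloor$ and $T=4^j\le n^{0.1}$.

Let $J=\sum_{k<j}\ell(R_k)$, which is $\mathcal P_j$-measurable. Let $Y_1,Y_2,\dots$ be the letters of $R_j,R_{j+1},\dots$, so that $X_{J+i}=Y_i$. For a measurable set $B$ of sequences and $0\le t\le T$, put
$$p(t)=Q\big((Y_{n-t+i})_{i\ge0}\in B\big).$$
Let $A\in\mathcal P_0$ have positive probability. Since $Q(J>T)\le2^{-j}$, Lemma 3 gives $P(J>T\mid A)\le C2^{-j/2}$. Applying that lemma also to each event $A\cap\{J=t\}$, we get
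$$\big|P((X_{n+i})_{i\ge0}\in B\mid A)-p(0)\big|\le Ce_j+C2^{-j/2}+\max_{t\le T}|p(t)-p(0)|.$$
This includes the case $A=\Omega$. It therefore suffices to bound the last term by $Cn^{-c}$.

Under $Q$, the length $U=\sum_{j\le k<K}\ell(R_k)$ is independent of $(R_k)_{k\ge K}$. Hence
$$|p(t)-p(0)|\le2Q(U\ge n-T)+d_{TV}(U+t,U).$$
The first term is at most $Cn^{-1/2}$ by Markov's inequality.

To bound the second, call the entries of $R_j,\dots,R_{K-1}$ *free*. Recursively, if a free word has level at least $2$ and does not have exactly two children, call its children free. Reveal the list sizes and, from the top down, the number of children of each free word of level at least $2$. When that number is two, reveal the entire word. Conditionally, the free words of level $1$ are independent with law $\nu_1$. Let $M$ be their number.

Conditionally, $U$ is thus a constant plus a sum of $M$ independent geometric variables. This law is unimodal, with largest atom at most $CM^{-1/2}$. Therefore
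$$d_{TV}(U+t,U)\le E_Q\min(1,CTM^{-1/2}).$$
The free descendants of an entry form a Galton–Watson process with offspring variable $N1_{\{N\ne2\}}$, which has mean $3/2$ and finite variance. By the Paley–Zygmund inequality, each $R_k$ contributes at least $c(3/2)^k$ to $M$ with probability at least $c$. These events are independent. Using the levels $0.4m\le k<K$, we find that $M\ge cn^{0.23}$ except with probability $Cn^{-c}$. On that event $TM^{-1/2}\le Cn^{-0.015}$. ∎

So $X$ is φ-mixing. We decrease $\varepsilon_*$ so that $\varphi(1)\le1/16$, and hence $\rho(1)\le1/2$.

### 3.4. From words to partial sums

**Lemma 5.**

1. *We have $\sigma_{2^k}\ge cb_k$ and $\sigma_n\to\infty$. In particular, $X$ is admissible.*
2. *For all $n,K$ and $x>0$,*
$$P(|S_n|>x)\le n2^{-K}+\frac4x\sum_{j<K}\nu_j(|s|).$$
3. *For each $\eta>0$ there is $\gamma(\eta)>0$, depending only on $\eta$, such that $\gamma_k\le\gamma(\eta)$ implies $P(|S_{2^k}|>\eta\sigma_{2^k})\le\eta$.*

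*Proof.* (1) The density of $\nu_{k+1}$ with respect to the law with independent children is at most $1.1$. Hence
$$\nu_{k+1}(s^2\ell)\le1.1\big(2\nu_k(s^2\ell)+4\cdot2^kb_k^2\big).$$
By (6) and induction, $\nu_k(s^2\ell)\le3\cdot2^kb_k^2$. It follows that $\nu_k(s^2;\ell\le6\cdot2^k)\ge b_k^2/2$.

Let $M_n=\max_{m\le n}|S_m|$. Since $\rho(1)\le1/2$, for $m\le n$ we have
$$\sigma_n^2\ge\sigma_m^2+\sigma_{n-m}^2-\sigma_m\sigma_{n-m}\ge\sigma_m^2/2.\tag{8}$$
Lemma 1 with $a=3\sigma_n$ now gives $EM_n^2\le C\sigma_n^2$.

Each entry of $R_j$ has conditional density at most $2$ with respect to $\nu_j$. By Markov's inequality and independence, the event
$$\sum_{j<k}\ell(R_j)\le4\cdot2^k,\qquad|R_k|\ge2$$
has probability at least $1/8$. Given this event, the first entry $v$ of $R_k$ has law $\nu_k$. If also $\ell(v)\le6\cdot2^k$, then $|s(v)|\le2M_{10\cdot2^k}$. Thus $b_k\le C\sigma_{10\cdot2^k}\le10C\sigma_{2^k}$. Together with (6) and (8), this gives $\sigma_n\to\infty$.

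(2) Let $Z=\sum_{j<K}s(R_j)$ be the sum of the letters to the right of the mark in $w_K$. Then $E|Z|\le2\sum_{j<K}\nu_j(|s|)$. Let $Z'$ be the corresponding sum after moving the mark cyclically $n$ places to the right. It has the same law as $Z$, and $S_n=Z-Z'$ except with probability at most $n2^{-K}$. Apply Markov's inequality.

(3) We have $\frac12\nu_j(|s|)\le\nu_{j+1}(|s|)\le2\nu_j(|s|)$, because $P(N=1)=1/2$ and $EN=2$. Apply (2) with $K=k+d$. Use these inequalities and (7) for $j\ge k-d$, and use $\nu_j(|s|)\le b_j$ and (6) for smaller $j$. With part (1), this gives
$$P(|S_{2^k}|>\eta\sigma_{2^k})\le2^{-d}+C\eta^{-1}\big((3/4)^d+d2^d\sqrt{\gamma_k}\big).$$
Choose $d$ large and then $\gamma(\eta)$ small. ∎

## 4. The counterexamples

**Lemma 6.** *Let $\tau$ be a rate with $W_\tau$ unbounded, and let $\mathcal K\subset\mathbb N$ be infinite. One can choose $(\varepsilon_k)$ with $e_0\le\varepsilon_*$ so that $\varphi\le\tau$ for every $\mu$, and*
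$$\sum_{j<q}\varepsilon_j\ge cW_\tau(2^q)\quad\text{for infinitely many }q\in\mathcal K.$$

*Proof.* Put $t_k=\tau(2^{20(k+1)})/(2C_1)$. Since $\tau(2^k)/\sqrt k$ decreases,
$$\sum_{k<q}\frac{t_k}{\sqrt{k+1}}\ge cW_\tau(2^q)-O(1).$$
We can therefore choose $q_0<q_1<\cdots$ in $\mathcal K$, with $q_0$ as large as we wish, such that
$$t_{q_i}\le\tfrac12t_{q_{i-1}},\qquad\sum_{q_{i-1}\le k<q_i}\frac{t_k}{\sqrt{k+1}}\ge cW_\tau(2^{q_i})\qquad(i\ge1).$$
For $m\ge q_0$, let $d_m=t_m$ if $m+1$ is one of the $q_i$, and let $d_m=t_m-t_{m+1}$ otherwise. Define
$$\varepsilon=\frac13\sum_{m\ge q_0}d_m\frac{1_{\{0,\dots,m\}}}{\sqrt{m+1}}.$$
The triangle inequality in $\ell^2$ gives $e_k\le\frac13\sum_{m\ge\max(k,q_0)}d_m\le t_{\max(k,q_0)}$. Summation by parts gives
$$\sum_{j<q_i}\varepsilon_j\ge\frac13\sum_{q_{i-1}\le m<q_i}d_m\sqrt{m+1}\ge\frac16\sum_{q_{i-1}\le k<q_i}\frac{t_k}{\sqrt{k+1}}.$$

By Proposition 4, $\varphi(n)\le\tau(n)/2+C_1n^{-c_1}\le\tau(n)$ for $n\ge n_0$, where $n_0$ depends only on $\tau$. Taking $q_0$ large ensures that $e_0\le\varepsilon_*$ and $\varphi(1)\le\tau(n_0)$. This covers $n<n_0$. ∎

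**Proof of Theorem 3(b).** By (4), $W_\tau$ is unbounded. Set
$$\theta=\liminf_k\frac{\ln(1/V(2^k))}{W_\tau(2^k)}.$$
If $\theta>2a$, the measure $x^2d\mu$ gives mass $O(e^{-2ay})$ to $\{x:W_\tau(|x|)>y\}$, because the jumps of $W_\tau$ are bounded. The integral in (4) is then finite. So (4) implies $\theta\le2a$.

Apply Lemma 6 to a set $\mathcal K$ along which the lower limit is attained. By (7) and Lemma 2, for large $q\in\mathcal K$,
$$\frac1{16}\sum_{j<q}\varepsilon_j\gamma_j^2\le\ln\frac{h_0}{h_q}\le(\theta+o(1))W_\tau(2^q).$$
Hence $\liminf\gamma_k^2\le C\theta$.

If $c_0$ is a sufficiently small absolute constant, Lemma 5(3) gives $P(|S_n|>\sigma_n/2)\le1/2$ for infinitely many $n$. The corresponding normal probability exceeds $0.6$, so the CLT fails. If (4) holds for every $a>0$, then $\theta=0$, and the same lemma gives the degenerate subsequence. ∎

**Proof of necessity in Theorem 1.** Suppose (1) fails, and fix $\eta>0$. Choose integers $1=N_1<N_2<\cdots$ with $N_{j+1}\ge2N_j$ and
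$$\int_{N_j\le|x|<N_{j+1}}x^2\exp\big(j^{-2}\sqrt{\lfloor\log|x|\rfloor}\big)\,d\mu\ge1.$$
Put $\tau=\eta/j$ on $[N_j,N_{j+1})$. This is a rate, and $W_\tau(x)\ge(\eta/j)\sqrt{\lfloor\log x\rfloor}$ on that interval. So (4) holds for every $a>0$. Theorem 3(b) gives the required sequence, with $\varphi(1)\le\eta$. ∎

**Proof of necessity in Theorem 2.** Suppose (2) fails. Take $(\varepsilon_k)$ from Lemma 6, so that $\sum\varepsilon_k=\infty$. Choose positive even integers $k_1,k_2,\dots$ with
$$k_i\ge10k_{i-1},\qquad\sum_{2k_{i-1}\le k<k_i/2}\varepsilon_k\ge i^2\qquad(i\ge2).$$
Put $x_i=2^{k_i/2-i}$. Let $\mu$ split mass $2^{-k_i}$ equally between $\pm x_i$ for each $i$, and put the remaining mass at $0$. The atoms $\pm x_i$ contribute $4^{-i}$ to the variance.

We claim that, for large $i$,
$$h_{k_i/2}\le200\cdot4^{-i}.\tag{9}$$
Write $s=s'+s''$, where $s'$ sums the letters of modulus at most $x_{i-1}$. Let $\kappa_k=\nu_k(s'^4)/\nu_k(s'^2)^2$. Comparison with independent children and (6) give
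$$\kappa_0\le2^{k_{i-1}},\qquad\kappa_{k+1}\le\frac{1.1(2\kappa_k+12)}{1.9^2}\le0.61\kappa_k+3.7.$$
Thus $\kappa_k\le16$ for $k\ge2k_{i-1}$. For these $k$, Hölder's inequality gives $\nu_k(|s'|)\ge\nu_k(s'^2)^{1/2}/4$.

Suppose (9) fails. Since $h_k$ is nonincreasing, (6) gives $\nu_k(s''^2)\le b_k^2/100$ for $k\le k_i/2$. For $2k_{i-1}\le k<k_i/2$, it follows that $\nu_k(|s|)\ge(0.9/4-0.1)b_k=b_k/8$. By (7), $\gamma_k\ge1/256$ on this range, so $h_{k_i/2}\le h_0e^{-ci^2}$. For large $i$ this is a contradiction, which proves (9).

Fix a large integer $d$. For large $i$, put $n=2^{k_i-d}$ and $b=b_{k_i-d}$. By (9), $b\le C2^{-d/2}x_i$. Lemma 5(2) with $K=k_i-d+3$ gives
$$\max_{m\le n}P(|S_m|>Cb)\le1/4.\tag{10}$$
Let $Z$ count the times $1\le t\le n$ with $|X_t|=x_i$. Then $EZ=2^{-d}$. Conditioning on the time of the $r$th occurrence gives
$$P(Z\ge r+1)\le(2^{-d}+\varphi(1))P(Z\ge r)\le\tfrac12P(Z\ge r).$$
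Hence $P(Z\ge1)\ge2^{-d-1}$. On this event, $\max_{m\le n}|S_m|\ge x_i/2$. Since $d$ is large, (10) and Lemma 1 yield
$$P(|S_n|>x_i/4)\ge2^{-d-2}.\tag{11}$$

Suppose that $(S_n-a_n)/c_n\Rightarrow N(0,1)$. Then (10) forces $|a_n|+c_n\le Cb$ for large $i$. As $i\to\infty$, the upper limit of the left side of (11) is therefore at most $P(|N(0,1)|\ge c2^{d/2})$. This contradicts (11) for large $d$. ∎

## 5. A covariance inequality across scales

We now turn to the positive results. The next lemma uses a stopping argument of John–Nirenberg type to obtain a bound linear in the mixing coefficient.

**Lemma 7.** *Let $g_1,\dots,g_N$ be centered, with $|g_i|\le1$, and put $\mathcal G_i=\sigma(g_1,\dots,g_i)$. Suppose that a σ-field $\mathcal A$ satisfies*
$$\varphi\big(\mathcal A\vee\mathcal G_i,\ \sigma(g_{i+1},\dots,g_N)\big)\le\phi\le1/4\qquad(0\le i<N).$$
*Put $v^2=\sum_{i,j}|Eg_ig_j|$. Then $|E(\sum_ig_i\mid\mathcal A)|\le C\phi(1+v)$ almost surely.*

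*Proof.* We may assume $v>0$. Fix $A\in\mathcal A$ of positive probability and put $P'=P(\cdot\mid A)$. Let $D_i$ be the density of $P'$ with respect to $P$ on $\mathcal G_i$.

Under either measure, the conditional law of $(g_{i+1},\dots,g_N)$ given $\mathcal G_i$ is within $\phi$, in total variation, of its unconditional $P$-law. Therefore
$$E(|D_N-D_i|\mid\mathcal G_i)\le4\phi D_i.\tag{12}$$

Let $G_i=g_1+\dots+g_i$. Every sum of consecutive $g_i$ has variance at most $v^2$. Chebyshev's inequality and Lemma 1 give $P(\max_{j>i}|G_j-G_i|>5v)\le2/9$.

Put $T_0=0$. Let $T_{r+1}$ be the first $j>T_r$ with $|G_j-G_{T_r}|>5v$, or $N$ if there is none. Under either measure, the conditional probability of $T_{r+1}<N$ given $\mathcal G_{T_r}$ is at most $2/9+\phi\le1/2$. Each stage changes $G$ by at most $5v+1$. Hence
$$P'(T_r<N)\le2^{-r},\qquad|E(G_N\mid\mathcal G_{T_r})|\le(r+2)(5v+1).$$
By (12) and optional stopping,
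$$E|D_{T_{r+1}}-D_{T_r}|\le E|D_N-D_{T_r}|\le4\phi P'(T_r<N).$$
Since $D_0=1$ and $EG_N=0$, we conclude that
$$|E_{P'}G_N|=\Big|\sum_{r\ge0}E\big[(D_{T_{r+1}}-D_{T_r})\,E(G_N\mid\mathcal G_{T_{r+1}})\big]\Big|\le4\phi(5v+1)\sum_{r\ge0}(r+3)2^{-r}.$$
As $A$ was arbitrary, the lemma follows. ∎

Let $\vartheta$ denote the shift of a strictly stationary sequence $X$.

**Proposition 8.** *Suppose that $\phi:=\varphi(2^{K-1})\le1/16$. For $K\le k<2K$, let $f_k$ be a centered function of $X_1,\dots,X_{2^k}$ with $|f_k|\le1$ and $Ef_k^2\le\delta$. Then, for $r\in\{2,3\}$,*
$$\sum_{K\le k<2K}\big|E[f_k\cdot(f_k\circ\vartheta^{r2^k})]\big|\le C\phi(1+\delta\sqrt K).$$

*Proof.* It suffices to sum over one residue class of $k$ modulo $3$. Choose integers $t_k\in[0,2^{k-1})$ and put
$$p_k=f_k\circ\vartheta^{-2^k-t_k},\qquad g_k=f_k\circ\vartheta^{(r-1)2^k-t_k}.$$
The sum to be bounded is $\sum|Ep_kg_k|$, whatever the $t_k$.

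Each $p_k$ is measurable with respect to $\mathcal A=\sigma(X_t:t\le0)$. Each $g_k$ depends on times in $(2^{k-1},3\cdot2^k]$. Within our residue class, these intervals are separated from each other, and from time $0$, by at least $2^{K-1}$.

Apply Lemma 7 to $(a_kg_k)$ for all rational $a_k\in[-1,1]$. By continuity, almost surely and for all $a_k\in[-1,1]$,
$$\sum_ka_kE(g_k\mid\mathcal A)\le C\phi\Big(1+\Big(\sum_{j,k}|a_ja_k|\,|Eg_jg_k|\Big)^{1/2}\Big).$$
Take $a_k=p_k\operatorname{sgn}(Ep_kg_k)$ and integrate. Since $E|p_jp_k|\le\delta$,
$$\sum_k|Ep_kg_k|\le C\phi\Big(1+\Big(\delta\sum_{j,k}|Eg_jg_k|\Big)^{1/2}\Big).\tag{13}$$

We now average over the shifts. Fix $j<k$ and $t_j$. By stationarity and Cauchy–Schwarz, the average of $|Eg_jg_k|$ over $t_k$ is at most
$$\sqrt\delta\,\Big\|2^{1-k}\sum_{0\le t<2^{k-1}}\pm\,g_j\circ\vartheta^t\Big\|_2$$
for suitable deterministic signs. Split this sum into residue classes of $t$ modulo $2^{j+1}$. Each class has $2^{k-j-2}$ terms, which depend on intervals separated by at least $2^j$. Since $\rho(2^j)\le1/2$, repeated halving bounds the variance of a class sum by $3^{k-j-2}\delta$.

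The average of $|Eg_jg_k|$ is therefore at most $C\delta(\sqrt3/2)^{k-j}$. So some choice of shifts gives $\sum_{j,k}|Eg_jg_k|\le CK\delta$. Insert this in (13). ∎

## 6. The variance bound and the positive results

Let $X$ be admissible. To prove (3), we may replace $X$ by its difference with an independent copy. This doubles $\sigma_n^2$. It at most doubles $\varphi$, because total variation distance is subadditive for product measures. So assume that $X$ and $-X$ have the same law.

As in [4, 6, 8], we repeatedly double the block length. We do so for a truncated variance, chosen so that the gain from raising the truncation level absorbs the errors caused by heavy tails.

### 6.1. A truncated square

Put
$$q=u^2-\tfrac14u^8,\qquad\chi(x)=\lambda^2q(x/\lambda)-q(x)\quad(1.3\le\lambda\le2).$$
Both functions are even and bounded, with bounded Lipschitz derivatives, uniformly in $\lambda$. Since $q'(x)=2x(1-x^6)_+$, both are nondecreasing on $[0,\infty)$. For $|x|\le1$ we have $\chi(x)=(1-\lambda^{-6})x^8/4$. Thus
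$$\tfrac34u^2\le q\le u^2,\qquad\chi\ge\tfrac16u^8,\qquad|q''-2|+|\chi''|\le Cu^6\ \text{ a.e.}\tag{14}$$

Define
$$\Delta f(x,y;z)=f(x+z+y)-f(x+z)-f(z+y)+f(z),$$
$$R(x,y,z)=|u(x)u(y)|\big(u(x)^6+u(y)^6+u(z)^6\big).$$
Then
$$|\Delta q(x,y;z)-2u(x)u(y)|+|\Delta\chi(x,y;z)|\le CR(x,y,z).\tag{15}$$
For $|x|,|y|\le1$, this follows from (14) and $\Delta f=\int_0^x\int_0^yf''(z+s+t)\,dt\,ds$. If, say, $|x|>1$, the left side is at most $C|u(y)|$, whereas $R\ge|u(y)|$.

Set $F(n,b)=Eq(S_n/b)$. For given $n$ and $b>0$, write
$$x_i=\frac{S_{in}-S_{(i-1)n}}b\quad(1\le i\le4),\qquad F=F(n,b),\qquad M=Eu(x_1)^8.$$

**Lemma 9.** *For each $\eta>0$ there is $C_\eta$, depending also on the process but not on $n$ or $b$, such that*
$$ER(x_i,x_j,z)\le\eta M+C_\eta(F^4+b^{-2})\tag{16}$$
*whenever $i<j$ and $z$ is a sum of at most two of $x_1,\dots,x_4$. Moreover, there are $C_*,\delta_*>0$, depending only on the process, such that*
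$$C_*b^{-2}\le F(n,b)\le\delta_*\quad\Longrightarrow\quad1.8\le\frac{F(2n,b)}{F(n,b)}\le2.2.\tag{17}$$

*Proof.* Shifting the block $x_j$ forward by $p$ steps changes it by at most $2\sigma_p/b$ in $L^2$. Since $u^4$ is $4$-Lipschitz,
$$Eu(x_i)^4u(x_j)^4\le(Eu(x_1)^4)^2+\rho(p)M+8\sigma_p\sqrt M/b.$$
Hölder's inequality gives $(Eu(x_1)^4)^2\le CF^{4/3}M^{2/3}$. Choosing $p$ large and using Young's inequality, we bound the right side by $\eta'M+C_{\eta'}(F^4+b^{-2})$, for any $\eta'>0$. Since $|u|$ is subadditive, Hölder's inequality also gives
$$ER(x_i,x_j,z)\le CM^{3/4}\big(Eu(x_i)^4u(x_j)^4\big)^{1/4}.$$
Another use of Young's inequality proves (16).

By symmetry, $Eu(x_i)=0$. The same shift therefore gives
$$|Eu(x_1)u(x_2)|\le C\rho(p)F+C\sigma_p\sqrt F/b.$$
Now $F(2n,b)-2F=E\Delta q(x_1,x_2;0)$ and $M\le4F/3$. By (15) and (16), with $p$ large and $\eta,\delta_*$ small, there is $C_*$ such that
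$$|F(2n,b)-2F|\le\tfrac1{10}(F+C_*b^{-2})\quad\text{whenever }F\le\delta_*.$$
This proves (17). ∎

### 6.2. The truncation levels

Put $\delta_k=k^{-1/2}$. We claim that there are $k_0$ and numbers $B_k$, $k\ge k_0$, such that
$$F(2^k,B_k)=\delta_k,\qquad B_{k+1}\ge1.3B_k,\qquad C_*B_k^{-2}\le\delta_k\le\delta_*.\tag{18}$$

Choose $k_1$ with $\sigma_{2^{k_1}}^2>C_*$. For fixed $n$, dominated convergence gives $b^2F(n,b)\to\sigma_n^2$ as $b\to\infty$. So for large $b$, (17) applies at $n=2^{k_1}$. It continues to apply under doubling until the first $k>k_1$ with $F(2^k,b)>\delta_*$. At that point
$$1\ge F(2^k,b)\ge1.8^{k-k_1}C_*b^{-2}.$$
This $k$ tends to infinity with $b$. Since $1.8>1.3^2$, we have $b\ge1.3^k$ when $b$ is large.

Let $k_0$ be such a $k$, so large that $C_*1.3^{-2j}\le\delta_j\le\delta_*$ for all $j\ge k_0$. By continuity there is $B_{k_0}\ge1.3^{k_0}$ with $F(2^{k_0},B_{k_0})=\delta_{k_0}$. Given $B_k$, the inequality $\chi\ge0$ and (17) give
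$$F(2^{k+1},1.3B_k)\ge\frac{1.8}{1.3^2}\,\delta_k\ge\delta_{k+1}.$$
Continuity supplies $B_{k+1}\ge1.3B_k$. This proves (18).

### 6.3. The recursion

Define
$$H_k=2^{-k}B_k^2\big[F(2^{k+1},B_k)-F(2^k,B_k)\big].$$
We use this difference because the main terms in its increments involve only nonadjacent blocks. By (17) and $q(x)\le x^2$,
$$0.8\,\delta_k\le2^kB_k^{-2}H_k\le1.2\,\delta_k,\qquad H_k\le1.2\cdot2^{-k}\sigma_{2^k}^2.\tag{19}$$

Use the notation $x_i,M$ with $n=2^k$ and $b=B_k$, and put
$$\Gamma_k=|Eu(x_1)u(x_4)|+2|Eu(x_1)u(x_3)|.$$
We claim that
$$H_{k+1}\ge\big(1-2\Gamma_k/\delta_k-O(k^{-3/2})\big)H_k.\tag{20}$$
Here and below, the constants in $O(\cdot)$ may depend on the process.

Let $\lambda=B_{k+1}/B_k$. If $\lambda>2$, then (19) gives $H_{k+1}/H_k\ge\frac43\delta_{k+1}/\delta_k\ge1$, so (20) holds.

Otherwise $1.3\le\lambda\le2$. Put $\tilde q=q+\chi$ and $F_i=E\tilde q(x_1+\dots+x_i)$. Then
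$$2^kB_k^{-2}H_{k+1}=\tfrac12(F_4-F_2)=(F_2-F_1)+(F_3-2F_2+F_1)+\tfrac12(F_4-2F_3+F_2).$$
By stationarity,
$$\begin{aligned}
F_2-F_1&=2^kB_k^{-2}H_k+E\chi(x_1)+E\Delta\chi(x_1,x_2;0),\\
F_3-2F_2+F_1&=E\Delta\tilde q(x_1,x_3;x_2),\\
F_4-2F_3+F_2&=E\Delta\tilde q(x_1,x_4;x_2+x_3).
\end{aligned}$$
Applying (14), (15) and (16), we obtain
$$2^kB_k^{-2}(H_{k+1}-H_k)\ge\big(\tfrac16-C\eta\big)M-\Gamma_k-CC_\eta(\delta_k^4+B_k^{-2}).$$
Fix $\eta$ so that the coefficient of $M$ is nonnegative. Since $\delta_k^3=k^{-3/2}$ and $B_k$ grows geometrically, (20) follows from (19).

### 6.4. Conclusion

**Proof of Theorem 3(a).** Apply Proposition 8 to $f_k=u(S_{2^k}/B_k)$ with $\delta=\frac43K^{-1/2}$. For large $K$, it gives
$$\sum_{K\le k<2K}\frac{\Gamma_k}{\delta_k}\le C\varphi(2^{K-1})\sqrt K\le C\sum_{K/2\le j<K}\frac{\varphi(2^j)}{\sqrt j}.$$
Also $\Gamma_k/\delta_k\le4\rho(2^k)\to0$, so we may take logarithms in (20) for large $k$. Summing over ranges $[K,2K)$ with $K$ a power of two, we get
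$$\ln H_k\ge-CW_\varphi(2^k)-O(1).$$
By (19), this proves (3) when $n$ is a power of two. Slow variation of $\sigma_n^2/n$ extends it to all large $n$. Since $\varphi(n)\to0$, we have $W_\varphi(n)=o(\sqrt{\log n})$.

Now return to the original sequence, and suppose that $EX_0^2e^{3C_0W_\varphi(|X_0|)}<\infty$. For each $\eta>0$, (3) gives $\eta\sigma_n\ge n^{1/3}$ for large $n$. The terms of $W_\varphi$ are nonincreasing and at most $1$, so $W_\varphi(n)\le3W_\varphi(n^{1/3})+2$. Hence
$$\frac n{\sigma_n^2}E[X_0^2;|X_0|>\eta\sigma_n]\le\frac{e^{2C_0}}\kappa E\big[X_0^2e^{3C_0W_\varphi(|X_0|)};|X_0|>n^{1/3}\big]\longrightarrow0.$$
This is (L). Peligrad's theorem [7] gives the WIP. ∎

**Proof of sufficiency in Theorems 1 and 2.** Since $W_\varphi(x)=o(\sqrt{\log x})$, condition (1) implies the moment condition of Theorem 3(a). If (2) holds and $\varphi\le\tau$, then $W_\varphi$ is bounded. That moment condition then reduces to finite variance, and (3) gives $\liminf\sigma_n^2/n>0$. ∎

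## References

1. R. C. Bradley, The central limit question under ρ-mixing, *Rocky Mountain J. Math.* 17 (1987), 95–114.
2. R. C. Bradley, Basic properties of strong mixing conditions. A survey and some open questions, *Probab. Surveys* 2 (2005), 107–144.
3. I. A. Ibragimov, Some limit theorems for stationary processes, *Theory Probab. Appl.* 7 (1962), 349–382.
4. I. A. Ibragimov, A note on the central limit theorems for dependent random variables, *Theory Probab. Appl.* 20 (1975), 135–141.
5. I. A. Ibragimov and Yu. V. Linnik, *Independent and Stationary Sequences of Random Variables*, Wolters-Noordhoff, 1971.
6. M. Matsui, Can we further improve the central limit theorem for stationary ρ-mixing sequences?, arXiv:2609.04638 (2026).
7. M. Peligrad, An invariance principle for φ-mixing sequences, *Ann. Probab.* 13 (1985), 1304–1313.
8. M. Peligrad, On the central limit theorem for ρ-mixing sequences of random variables, *Ann. Probab.* 15 (1987), 1387–1394.
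9. M. Peligrad, On Ibragimov–Iosifescu conjecture for φ-mixing sequences, *Stochastic Process. Appl.* 35 (1990), 293–308.
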